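\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,a4wide,enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathscr H}
\newcommand{\LL}{\mathcal L}
\newcommand{\W}{\mathcal W}
\newcommand{\K}{\mathcal K}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
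\DeclareMathOperator{\im}{Im}

\begin{document}

\title[L\"uscher's quantization condition]{L\"uscher's quantization condition for the weakly coupled $\phi^4_2$ quantum field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $\phi^4$ quantum field theory in two space-time dimensions, at small fixed coupling, on a circle of length $L$. We prove that its even energy levels below $(4-\ve)m$ are given by L\"uscher's quantization condition, up to errors that are exponentially small in $L$. The mass $m$ and the scattering matrix in this condition are those of the theory on the line, defined by Haag--Ruelle theory. The correspondence between levels and solutions is one-to-one, holds at every total momentum, and is uniform down to the two-particle threshold. For non-integrable relativistic field theories, this relation had been derived only order by order in perturbation theory.
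\end{abstract}

\maketitle
{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction}

Scattering amplitudes are the main link between quantum field theory and experiment. They refer to particles that separate without limit. Non-perturbative computations, in contrast, take place in a finite box, where the spectrum is discrete and no scattering states exist.

L\"uscher \cite{L2,L3} found that the box nevertheless retains the scattering data. The effects of a periodic volume are of two kinds. Virtual particles can travel around the box, which gives corrections that are exponentially small in its length. Two real particles collide repeatedly, which shifts their energy by a power of the length, and this shift depends only on the phase shift in infinite volume. The resulting quantization condition is the standard method for computing hadron scattering in lattice QCD \cite{BDY}. Its derivation in field theory rests on an analysis of Feynman diagrams to all orders.

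The purpose of this article is to prove the quantization condition, without recourse to perturbation series, in an interacting relativistic field theory with no cutoffs. We consider a scalar field on the circle $\R/L\Z$ with Hamiltonian
\begin{equation}\label{H}
H_L=\int_0^L \wick{\tfrac12\big(\pi^2+(\partial_x\phi)^2+\phi^2\big)+\tfrac\lambda4\phi^4}\dd x-\mathrm{const}.
\end{equation}
Wick ordering refers to the free field of mass one on the line, and the constant is chosen so that the ground state $\Omega_L$ has energy zero. The operator $H_L$ commutes with the total momentum $P\in\frac{2\pi}L\Z$ and with the symmetry $\phi\to-\phi$, to which the words \emph{even} and \emph{odd} refer when applied to states. The coupling $\lambda>0$ is small and does not depend on $L$. The theory on the line then has a particle of mass $m$ close to $1$, with dispersion relation $\omega(p)=\sqrt{p^2+m^2}$. In the even sector, particle production begins at energy $4m$.

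\subsection{Description of main results}
Let $S(p_1,p_2)$, $p_1>p_2$, be the two-particle scattering matrix on the line. In one space dimension L\"uscher's condition, also called the Bethe--Yang equation, reads \cite{L2,LW}
\begin{equation}\label{BY}
e^{ip_1L}S(p_1,p_2)=1,\qquad p_1+p_2=P,\qquad E=\omega(p_1)+\omega(p_2).
\end{equation}

\textit{Scattering on the line.} Theorem \ref{thm1} expresses $S$ through a real function $\kappa_P$ that is analytic across the two-particle threshold. This gives \eqref{BY} a form which remains meaningful at the threshold.

\textit{Energy levels on the circle.} Theorem \ref{thm2} is the main result. It states that the even excited levels $E_n$ of $H_L$ below $(4-\ve)m$ are in bijection with the solutions $E_n^{\rm BY}$ of the quantization condition, and that
\[
|E_n-E_n^{\rm BY}|\le Ce^{-cL}.
\]

\subsection{Discussion}
The first difficulty is to exclude additional levels. The interaction is extensive and does not conserve the particle number, so that it is not a small perturbation when $L$ is large. We prove an operator inequality, uniform in $L$, which says that every even state of low energy overlaps with the states created from the vacuum by two fields. Its proof uses repeated integration by parts in the Euclidean measure.

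This inequality allows us to eliminate the remaining degrees of freedom exactly. What is left is a self-consistent equation for the energy, with an energy-dependent two-particle operator. The second difficulty is to show that this operator has short range and depends only weakly on $L$. We obtain both properties by interpolating between its operator norm and rough bounds on the two- and four-point functions.

The result has three limitations. The coupling is small, the rate $c$ is not the optimal one, and space is one-dimensional.

\medskip
\textbf{Organization of the article.} The theorems are stated in Section \ref{s:main}. Section \ref{s:red} introduces the effective two-particle operator, and Section \ref{s:eff} describes its kernel. Sections \ref{s:line} and \ref{s:circle} contain the proofs of Theorems \ref{thm1} and \ref{thm2}. The estimates on the Euclidean measure are proved in Sections \ref{s:cov} and \ref{s:form}.

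\section{Main results}\label{s:main}

We begin with the known properties of the model on which we rely.

\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item \textit{Finite volume} \cite{GJ,GRS1,GRS2,HK}. Let $\mu_{\beta,L}$ be the Euclidean $\phi^4_2$ measure on the torus with time period $\beta$ and space period $L$. Its lattice approximations converge, together with their partition functions and sharp-time fields. Exchanging the axes maps $\mu_{\beta,L}$ to $\mu_{L,\beta}$. The operator $e^{-\beta H_L}$ is trace class, $\Omega_L$ is unique, and $\mu_{\beta,L}$ is the periodic path measure of $H_L$. As $\beta\to\infty$ it converges to the stationary path measure $\mu_{\infty,L}$. The Hilbert space is the $L^2$ space of the time-zero field under $\mu_{\infty,L}$.

\item \textit{Infinite volume} \cite{GJS,GJ}. For small $\lambda$ there is a Euclidean invariant, even, reflection positive $\phi^4_2$ measure $\mu$ on the plane. It defines a Haag--Kastler theory with Hamiltonian $H$ and unique vacuum $\Omega$, and the time-zero fields are affiliated with the local algebras. The lowest nonzero mass $m$ is isolated. The K\"all\'en--Lehmann measure $\varrho$ is supported in $[m^2,\infty)$ and has an atom $Z$ at $m^2$. As $\lambda\to0$, we have $m\to1$ and $Z\to1$. Finally, $\mu_{L,L}\to\mu$ weakly as $L\to\infty$.\footnote{Both $\mu$ \cite{RZZ} and the limit points of $\mu_{L,L}$ are invariant under the stochastic quantization equation on the plane, whose invariant measure is unique at weak coupling \cite[Theorem 1.1]{BDW}. See \cite{AHZ} for the classical uniqueness theorem for Gibbs states.}

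\item \textit{Haag--Ruelle theory} \cite{Araki}. There are isometries $\Omega^\pm$ from $L^2_{\rm sym}(\R^2)$ into the even states, which intertwine $\omega(p_1)+\omega(p_2)$ and $H$. For a total set of symmetrized products $f_1\otimes_sf_2$,
\[
\Omega^\pm(f_1\otimes_sf_2)=\lim_{\tau\to\pm\infty}e^{iH\tau}A_1(\tau)A_2(\tau)\Omega .
\]
Here $A_i(\tau)\Omega=e^{-iH\tau}f_i$ and $A_i(\tau)^*\Omega=0$, and $\|A_i(\tau)\|$ grows at most polynomially. There are disjoint compact intervals $V_1,V_2$ with the following property. For each $c>0$ and all $R\ge1+|\tau|$, the operator $A_i(\tau)$ is localized, up to $O(R^{-\infty})$ in norm, in the double cone over $\tau V_i+[-cR,cR]$.
\end{enumerate}

\textit{Convention.} We fix $\ve\in(0,1)$ and put $E_*=4-\ve/2$. A \emph{constant} is a positive number that depends only on $\ve$; further dependence is shown by a subscript. The values of $C$ and $c$ may vary between occurrences. Throughout, $\lambda\le\lambda_0$ for a small constant $\lambda_0$, which is chosen last. In particular $m,Z\ge\frac12$ and $(4-\ve)m\le4-3\ve/4$.

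\begin{definition}
Let $E_P(q)=\omega(P/2+q)+\omega(P/2-q)$. We call $P\in\R$ \emph{admissible} if $E_P(0)<E_*$. In this case $\xi_P\in(0,4)$ is defined by $E_P(\sqrt{\xi_P})=E_*$.
\end{definition}

We write $p_{1,2}=P/2\pm q$ and $\xi=q^2$. Even analytic functions of $q$ are regarded as analytic functions of $\xi$, also for $\xi\le0$.

\begin{theorem}\label{thm1}
There are constants $\eta,\gamma\in(0,1)$ with the following property. For every admissible $P$ there is a real analytic function $\kappa_P$ on $I_P=[-\eta,\xi_P]$, continuous in $P$ and satisfying $|\kappa_P|+|\kappa_P'|\le C\lambda^\gamma$, such that
\begin{equation}\label{S}
\Omega^-F=\Omega^+(SF),\qquad S(p_1,p_2)=\frac{q-i\kappa_P(q^2)}{q+i\kappa_P(q^2)}\quad(q>0),
\end{equation}
for all $F\in L^2_{\rm sym}(\R^2)$ supported in $\{\omega(p_1)+\omega(p_2)<E_*\}$.
\end{theorem}

In terms of the phase shift, $S=e^{2i\delta}$, this says that $\kappa_P=-q\tan\delta$. By analyticity, $\kappa_P$ is determined on all of $I_P$ by the scattering matrix.

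For $P\in\frac{2\pi}L\Z$, let $E_1\le E_2\le\dots$ be the eigenvalues of $H_L$, repeated according to multiplicity, on the even states of momentum $P$ that are orthogonal to $\Omega_L$.

\begin{theorem}\label{thm2}
There are constants $C,c,L_0$ such that the following holds for all $L\ge L_0$ and $P\in\frac{2\pi}L\Z$. If $P$ is not admissible, then $E_1>(4-\ve)m$. If $P$ is admissible, let $\xi_1<\dots<\xi_N$ be the solutions in $I_P$ of
\begin{equation}\label{QC}
q\tan\Big(\frac{qL}2+\frac{PL}4\Big)=\kappa_P(\xi),\qquad \xi=q^2 .
\end{equation}
Put $E_n^{\rm BY}=E_P(\sqrt{\xi_n})$ for $n\le N$, and $E_n^{\rm BY}=\infty$ for $n>N$. Then
\[
|E_n-E_n^{\rm BY}|\le Ce^{-cL}\qquad\text{whenever}\qquad\min\{E_n,E_n^{\rm BY}\}\le(4-\ve)m ,
\]
and these eigenvalues are simple.
\end{theorem}

\begin{remark}
We add three comments.
\begin{enumerate}[leftmargin=*]
\item For $q>0$, equation \eqref{QC} is equivalent to \eqref{BY}, by \eqref{S}.
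\item The proof shows that $\xi_n>(\pi/L)^2$ for $n\ge2$. Thus the continuation of $\kappa_P$ to $\xi\le0$ can matter only for the lowest level.
\item Since $\ve$ is arbitrary, the energy window can be taken as close to the inelastic threshold $4m$ as we wish, at the price of a smaller $\lambda_0$.
\end{enumerate}
\end{remark}

In numerical work the condition is used in the opposite direction, to obtain $S$ from a known level. This is justified by the following consequence.

\begin{corollary}\label{cor}
Let $L\ge L_0$, $n\ge2$ and $E_n\le(4-\ve)m$. Then $E_n=\omega(p_1)+\omega(p_2)$ for a unique pair $p_1>p_2$ with $p_1+p_2=P$, and
\[
|S(p_1,p_2)-e^{-ip_1L}|\le Ce^{-cL}.
\]
\end{corollary}

\subsection{Comparison with previous results}\
\medskip

\noindent(1) In quantum mechanics, relations between level shifts and phase shifts go back to the 1950s; see for instance \cite{HY}. L\"uscher treated massive field theories, first for one-particle states \cite{L1} and then for scattering states \cite{L2,L3}. The two-dimensional case was developed further by L\"uscher and Wolff \cite{LW}, and nonzero total momentum was included in \cite{RG,KSS}. The field-theoretic arguments in these works apply to general interactions, but they hold order by order in perturbation theory. We take two ideas from \cite{L2}: the reduction to an energy-dependent two-particle problem, and the comparison of momentum sums with integrals. We do not prove the formula of \cite{L1} for the mass shift.

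\medskip
\noindent(2) For integrable models the Bethe--Yang equations are part of the exact solution. Bajnok and L\'ajer \cite[Section 5.2]{BL} state their validity for non-integrable models as an expectation, and test it numerically in the broken phase of $\phi^4_2$. We are not aware of an earlier proof for any non-integrable relativistic field theory.

\medskip
\noindent(3) The particle structure on the line was obtained by Glimm, Jaffe and Spencer \cite{GJS} with cluster expansions, and Proposition \ref{p:comp} below is a finite-volume counterpart of their description of the low-energy states. Spencer \cite{Sp} proved the decay of the Bethe--Salpeter kernel. On this basis, Spencer and Zirilli \cite{SZ} and Dimock and Eckmann \cite{DE} established two-particle unitarity and analyzed the threshold. Theorem \ref{thm1} is therefore known in substance. We prove it because we must identify $S$ with the particular function $\kappa_P$ that governs the finite volume.

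\medskip
\noindent(4) Our Euclidean estimates start from the Helffer--Sj\"ostrand representation \cite{HS}. Perturbative analyses of the associated Witten Laplacian on lattices can be found in \cite{BM}, and iterated variance identities in \cite{Led}. The control of the continuum limit uses the log-Sobolev criterion of Bauerschmidt and Dagallier \cite{BD}, the skeleton inequalities \cite{BFS1,BFS2}, and a variational estimate in the manner of \cite{BG}. Duch and Gubinelli \cite{DG} recently used a related lower bound on local Rayleigh quotients to prove a mass gap. We need a bound from both sides.

\section{The reduction to two particles}\label{s:red}

Here we replace the eigenvalue problem for $H_L$ by a self-consistent equation for functions of two variables. The two estimates that make this possible are stated now and proved in Section \ref{s:cov}.

Fix an even function $0\le\chi\in C_c^\infty(-1,1)$ with $\hat\chi(k)\ge ce^{-k^2/2}$. An example is $e^{-x^2}(\chi_0*\chi_0)(x)$ for a narrow even bump function $\chi_0$. Let $\Phi(\tau,x)=\int\chi(x-y)\phi(\tau,y)\dd y$, where $\tau$ is Euclidean time, and let $\Phi(x)=\Phi(0,x)$.

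For $L\le\infty$ let $\HH_L^+$ be the space of even states orthogonal to the vacuum. The index $L=\infty$ is usually omitted. Given $t,g>0$, we define $T_L=e^{-tH_L}$ on $\HH_L^+$, and for symmetric $\psi\in L^2$ we put
\[
J_L\psi=g\iint\psi(x,y)\big(\Phi(x)\Phi(y)-\la\Omega_L,\Phi(x)\Phi(y)\Omega_L\ra\big)\Omega_L\dd x\dd y .
\]

\begin{proposition}[Completeness]\label{p:comp}
There are constants $t,g,b\ge1$ such that, for $2\le L<\infty$,
\begin{equation}\label{comp}
\|J_L\|^2\le b\qquad\text{and}\qquad T_L-J_LJ_L^*\le\theta:=e^{-(4-\ve/4)t}\quad\text{on }\HH_L^+ .
\end{equation}
\end{proposition}

\begin{proposition}[Volume dependence]\label{p:vol}
Let $F=\phi(f_1)\cdots\phi(f_n)$ with $\|f_i\|_{H^{-1}}\le1$. Sharp-time test functions are allowed.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item We have $|\E_\mu F|\le C_n$. If $L$ is large and all $f_i$ are supported in an open square of side $4L/5$, with sides parallel to the axes, then $|\E_{\mu_{\infty,L}}F-\E_\mu F|\le C_ne^{-cL}$.
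\item The truncated expectation under $\mu$ of any four fields $\partial_x^{r_i}\Phi(\tau_i,x_i)$ with $r_i\le r$ is bounded by $C_r\lambda$.
\end{enumerate}
\end{proposition}

By (F2), if $F$ and $F'$ depend on the field on opposite sides of a strip of width $R$, then
\begin{equation}\label{cluster}
|\Cov_\mu(F,F')|\le e^{-mR}\|F\|_{L^2(\mu)}\|F'\|_{L^2(\mu)} .
\end{equation}

\begin{lemma}
The inequalities \eqref{comp} also hold for $L=\infty$.
\end{lemma}

\begin{proof}
For $\psi\in C_c^\infty$ we have $\|J_L\psi\|\to\|J\psi\|$, which gives the first inequality. Next, let $F$ be an even polynomial in compactly supported fields at positive times. Let $\Psi_L\in\HH_L^+$ be the vector that it defines, with the vacuum component removed. For $L=\infty$ such vectors are dense. By Proposition \ref{p:vol}, $\|\Psi_L\|$ and $\la\Psi_L,T_L\Psi_L\ra$ converge to their values at $L=\infty$.

It remains to consider $J_L^*\Psi_L(x,y)=g\Cov(\Phi(x)\Phi(y),F)$. The points $x,y$ and the support of $F$ lie in an arc of length $2L/3+O(1)$. Hence this function differs by $O(e^{-cL})$ from $J^*\Psi_\infty$, evaluated at suitable lifts of $x,y$ to $\R$. By \eqref{cluster} and evenness, $J^*\Psi_\infty$ decays exponentially in $|x|+|y|$. Therefore $\|J_L^*\Psi_L\|\to\|J^*\Psi_\infty\|$.
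\end{proof}

\begin{definition}
For $L\le\infty$ and $z>\theta$, the \emph{effective operator} is
\[
M_L(z)=J_L^*(z-T_L+J_LJ_L^*)^{-1}J_L=\sum_{n\ge0}\frac{M_{n,L}}{(z+b)^{n+1}},\qquad M_{n,L}=J_L^*(T_L-J_LJ_L^*+b)^nJ_L .
\]
\end{definition}

The series converges because \eqref{comp} gives
\begin{equation}\label{Mn}
\|M_{n,L}\|\le bR_0^n,\qquad R_0:=\theta+b .
\end{equation}
We use the variable $z=e^{-tE}$ in the range $z\ge z_*:=e^{-tE_*}>\theta$.

\begin{proposition}[Reduction formula]\label{p:BS}
Let $L<\infty$, and let $e_1(z)\ge e_2(z)\ge\dots$ be the eigenvalues of $M_L(z)$ at total momentum $P$. For $z>\theta$,
\[
e^{-tE_n}=z\quad\text{if and only if}\quad e_n(z)=1 .
\]
Moreover, $e_n(z')\le(1-c(z'-z))\,e_n(z)$ for $\theta<z\le z'\le2$.
\end{proposition}

\begin{proof}
The operator $J_L$ is compact, because $\chi$ is smooth. The first claim is then the Birman--Schwinger principle for $T_L=(T_L-J_LJ_L^*)+J_LJ_L^*$. The second follows from the min-max principle, since $\frac{z-y}{z'-y}\le1-\frac{z'-z}{2+b}$ for $y\in[-b,\theta]$.
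\end{proof}

\section{Analysis of the effective operator}\label{s:eff}

We show that $M(z)$ is a multiplication operator plus a small analytic kernel. Up to an exponentially small error, $M_L(z)$ is obtained from it by replacing integrals with sums. All bounds in this section are uniform in $P$.

At total momentum $P$, a symmetric function of two variables is an even function of the relative momentum $k$. On the circle, $k$ ranges over $\Gamma=P/2+\frac{2\pi}L\Z$. For a function $v$ and a kernel $w$, we write $v+w$ for the operator
\[
\psi\mapsto v(k)\psi(k)+\int w(k,k')\psi(k')\frac{\dd k'}{2\pi}.
\]
We write $[v+w]_L$ for the operator on $\ell^2_{\rm even}(\Gamma)$ in which the integral is replaced by $L^{-1}\sum_{k'\in\Gamma}$. The functions below are even in each momentum, real for real momenta, and continuous in $P$. We put $\la k\ra=(1+|k|^2)^{1/2}$.

\subsection{Kernel estimates}

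\begin{lemma}\label{l:K}
Let $K_{j,L}=J_L^*T_L^jJ_L$, $j\ge0$. At total momentum $P$ we have $K_j=\alpha_j+u_j$, where $\alpha_j$ and $u_j$ are analytic for $|\im k|,|\im k'|\le\sigma_0$, with a constant $\sigma_0$. On this set, for every $N$,
\[
|\alpha_j(k)|\le C_N\la k\ra^{-N},\qquad|u_j(k,k')|\le C_N\lambda^{1/2}\la k\ra^{-N}\la k'\ra^{-N}.
\]
If $jt\le L/2$, then $\|K_{j,L}-[\alpha_j+u_j]_L\|\le Ce^{-cL}$.
\end{lemma}

\begin{proof}
Let $G_j(x)=\E_\mu[\Phi(0,0)\Phi(jt,x)]$. The kernel of $K_j$ in position space is
\[
g^2\big(G_j(x-x')G_j(y-y')+G_j(x-y')G_j(y-x')+U_j(x,y,x',y')\big),
\]
where $U_j$ is the truncated four-point function. By \eqref{cluster}, $G_j$ and its derivatives decay exponentially, uniformly in $j$. Four points of diameter $R$ leave a gap of length at least $R/3$. Hence the derivatives of $U_j$ are $O(e^{-R/6})$, and they are also $O(\lambda)$ by Proposition \ref{p:vol}(ii). Taking the geometric mean and Fourier transforming gives the bounds. We note that
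\begin{equation}\label{alpha}
\alpha_j(k)=2g^2\hat G_j(P/2+k)\hat G_j(P/2-k),\qquad\hat G_j(p)=\hat\chi(p)^2\int\frac{e^{-jt\sqrt{p^2+s}}}{2\sqrt{p^2+s}}\dd\varrho(s).
\end{equation}

Any four points on the circle can be lifted to an interval of length $3L/4$. By Proposition \ref{p:vol}(i), their truncated function equals $U_j$ at this lift, up to $O(e^{-cL})$. Every other lift, modulo a common translation, has diameter at least $L/4$. Thus the truncated function on the circle is the periodization of $U_j$, up to $O(e^{-cL})$ pointwise. The same holds for $G_j$. The periodized kernels define $[\alpha_j+u_j]_L$, and the error has operator norm at most $CL^2e^{-cL}$.
\end{proof}

\begin{proposition}\label{p:M}
There are constants $\sigma_1,\gamma$ and $R_1<z_*+b$ such that $M_n=v_n+w_n$, where $v_n,w_n$ are analytic for $|\im k|,|\im k'|\le\sigma_1$ and satisfy there
\begin{equation}\label{vw}
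|v_n(k)|\le CR_1^n\la k\ra^{-2},\qquad|w_n(k,k')|\le C\lambda^\gamma R_1^n\la k\ra^{-2}\la k'\ra^{-2}.
\end{equation}
Define $d_z=1-\sum_nv_n(z+b)^{-n-1}$ and $w_z=\sum_nw_n(z+b)^{-n-1}$. Then, for $z\ge z_*$,
\begin{equation}\label{ML}
1-M(z)=d_z-w_z,\qquad\big\|1-M_L(z)-[d_z-w_z]_L\big\|\le Ce^{-cL}.
\end{equation}
\end{proposition}

\begin{proof}
\textit{Rough bounds.} Expanding the power in $M_{n,L}$ gives a linear combination of products of at most $n+1$ operators $K_{j,L}$ with $j\le n$. The absolute values of the coefficients sum to at most $(2+b)^n$. We insert $K_j=\alpha_j+u_j$. The terms without a factor $u_j$ form $v_n$, and the others form $w_n$. In each term the decay $\la\cdot\ra^{-N}$ is needed in at most two factors. Hence, on the strip of width $\sigma_0$,
\begin{equation}\label{rough}
|v_n(k)|\le C_NC^n\la k\ra^{-N},\qquad|w_n(k,k')|\le C_NC^n\lambda^{1/2}\la k\ra^{-N}\la k'\ra^{-N},
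\end{equation}
with $C$ independent of $N$. By analyticity and Poisson summation, replacing one internal momentum sum by an integral produces an error with an extra factor $e^{-\sigma_0L}$. Together with Lemma \ref{l:K}, this gives
\begin{equation}\label{roughL}
\|M_{n,L}-[v_n+w_n]_L\|\le C^{n+1}e^{-cL}\qquad(nt\le L/2).
\end{equation}

\textit{Bounds with the correct growth in $n$.} Fix $R_0<R'<R_1<z_*+b$. By continuity, \eqref{Mn} holds at every $P$. Since $w_n$ is compact, it follows that $\sup_\R|v_n|\le bR_0^n$ and $\|w_n\|\le2bR_0^n$. The three lines theorem and \eqref{rough} give $|v_n|\le CR'^n$ on a strip of sufficiently small constant width $\sigma_1\le\sigma_0/2$.

By \eqref{rough}, the kernel of $w_n$ in position space is bounded by $C^{n+1}e^{-\sigma_0(|x|+|x'|)}$. We write $w_n(k,k')$ as its Fourier transform, and use the operator norm on the square $|x|,|x'|\le\ell$. On the strip of width $\sigma_1$ this yields
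\[
|w_n(k,k')|\le4b\ell e^{2\sigma_1\ell}R_0^n+C^{n+1}e^{-\sigma_0\ell/2}.
\]
Choose $\ell=C'(n+1)$ with $C'$ large, and then $\sigma_1$ small. The right side is then at most $CR'^n$.

\textit{Interpolation.} We multiply the power $1-2\gamma$ of these bounds with the power $2\gamma$ of \eqref{rough}. For $\gamma$ small and $N=1/\gamma$ we obtain \eqref{vw}. To prove \eqref{ML}, use \eqref{roughL} for $n\le c'L$, where $c'$ is a small constant, and use \eqref{Mn} and \eqref{vw} for $n>c'L$.
\end{proof}

\subsection{The diagonal part}

\begin{lemma}\label{l:d}
Let $y_k=e^{-tE_P(k)}$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item For real $k$ and $z\in[z_*,1]$ with $z\ne y_k$, we have $d_z(k)/(z-y_k)\ge c$.
\item There are constants $\sigma\le\sigma_1$ and $\eta$ with the following property. Let $P$ be admissible, let $\xi=q^2$ lie in the complex $2\eta$-neighbourhood $\mathcal U$ of $[0,\xi_P]$, and let $z=e^{-tE_P(q)}$. Then $|\im q|\le\sigma/2$, and
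\[
d_z(k)=\frac{k^2-\xi}{r(k)},\qquad c\la k\ra^2\le|r(k)|\le C\la k\ra^2\qquad(|\im k|\le\sigma).
\]
The function $r$ is analytic in $(k,\xi)$, even in $k$, and real for real arguments.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{alpha}, $\alpha_j(k)=\int y^j\dd\pi(y)$ for a positive measure $\pi$ on $[0,y_k]$ with an atom at $y_k$. Its mass $\alpha_0(k)$ is at most $b$, and it is at least $c$ if $y_k>\theta$. Now $v_n$ is the same polynomial in the $\alpha_j$ as $M_n$ is in the $K_j$. Hence $v_n(k)=\la1,(Y+b)^n1\ra$, where $Y=y-|1\ra\la1|$ acts on $L^2(\pi)$.

Since $v_n(k)\le bR_0^n$, the spectral measure $\pi'$ of $Y$ in the vector $1$ is supported in $[-b,\theta]$. By the formula for rank-one perturbations,
\[
d_z(k)=1-\int\frac{\dd\pi'(y)}{z-y}\quad(z>\theta),\qquad\frac1{d_z(k)}=1+\int\frac{\dd\pi(y)}{z-y}\quad(z>\max\{\theta,y_k\}).
\]
If $y_k\le\theta$, the second identity gives $d_z(k)\ge c$. If $y_k>\theta$, it gives
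\begin{equation}\label{zero}
d_{y_k}(k)=0,
\end{equation}
while the first identity gives $\partial_zd_z(k)\ge\alpha_0(k)(1+b)^{-2}\ge c$ on $(\theta,1]$.

(ii) For $\xi$ in a small constant neighbourhood of $[0,\xi_P]$, we have $|z+b|\ge R_1+c$ and $|\im q|\le\sigma_1/2$. By analytic continuation of \eqref{zero}, $d_z(\pm q)=0$. Hence $(k^2+1)d_z(k)/(k^2-\xi)$ is analytic for $|\im k|\le\sigma_1$, and it is bounded there by the maximum principle. For real $k$ and $\xi\in[0,\xi_P]$ it is at least $c$. This follows from (i), because the derivative of $E_P$ with respect to $k^2$ is bounded below on bounded sets. By the Cauchy estimates, its modulus is at least $c/2$ on a smaller complex neighbourhood. We choose first $\sigma$ and then $\eta$ accordingly.
\end{proof}

From now on $z=e^{-tE_P(q)}$, unless stated otherwise, and we write $d,w$ for $d_z,w_z$. Let $\mathcal B$ be the Banach space of even functions that are bounded and continuous for $|\im k|\le\sigma$ and analytic in the interior. The operator
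\begin{equation}\label{K}
(\K\vp)(k)=\int_{\R+i\sigma}\frac{w(k,k')\vp(k')}{d(k')}\frac{\dd k'}{2\pi}
\end{equation}
has norm $O(\lambda^\gamma)$ on $\mathcal B$.

\begin{definition}\label{d:kappa}
For $\xi\in\mathcal U$ we put $\vp_\xi=(1-\K)^{-1}w(\cdot,q)$ and $\kappa_P(\xi)=-\frac12r(q)\vp_\xi(q)$.
\end{definition}

The function $\kappa_P$ is analytic and $O(\lambda^\gamma)$ on $\mathcal U$. Its derivative is therefore $O(\lambda^\gamma)$ on $I_P$. For real $\xi$, the operator $\K$ preserves the functions that are real on $\R$, and $q$ is real or imaginary. Thus $\kappa_P(\xi)$ is real.

\section{Scattering states on the line}\label{s:line}

In this section we prove Theorem \ref{thm1}. We construct states of the field theory from the solutions of $M(z)\psi=\psi$, and we compare them with the Haag--Ruelle states by means of $J^*$.

We regard $F\in L^2_{\rm sym}(\R^2)$ as a function of $P\in\R$ and $q>0$. We abbreviate $E=E_P(q)$ and put
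\[
(\W_0F)(x,y)=\iint F(P,q)\,e^{iP(x+y)/2}\cos(q(x-y))\dd P\dd q .
\]
The next lemma is a form of the usual asymptotic condition.

\begin{lemma}\label{l:LSZ}
There is a bounded continuous function $\zeta(P,q)>0$ such that, for all $F$,
\[
\lim_{\tau\to\pm\infty}\big\|J^*e^{-iH\tau}\Omega^\pm F-\W_0(e^{-iE\tau}\zeta F)\big\|=0 .
\]
\end{lemma}

\begin{proof}
Since $J$ is bounded, it suffices to treat the products in (F3), and we may replace $e^{-iH\tau}\Omega^\pm F$ by $A_1(\tau)A_2(\tau)\Omega$. Applying $J^*$ gives $g\la\Phi(x)\Phi(y)A_1A_2\ra$, where the brackets denote the vacuum expectation.

Let $R=1+|\tau|+|x|+|y|$ be large. Since $V_1$ and $V_2$ are disjoint, some interval of length $cR$ separates the four sets $\{x\},\{y\},\tau V_1,\tau V_2$ into two nonempty groups. With an error $O(R^{-\infty})$ we may localize $A_1,A_2$ as in (F3). We may also replace $\Phi$ by $\Phi\mathbf 1(|\Phi|\le R)$, because all moments of $\Phi$ are finite. In a theory with a mass gap, the truncated expectation of two bounded local operators is at most the product of their norms times an exponentially decreasing function of their distance \cite{Fr}. Hence the truncated four-point function is $O(R^{-\infty})$.

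All four operators have mean zero, and $\la A_1A_2\ra=0$. Therefore
\[
\la\Phi(x)\Phi(y)A_1A_2\ra=\la\Phi(x)A_1\ra\la\Phi(y)A_2\ra+\la\Phi(x)A_2\ra\la\Phi(y)A_1\ra+O(R^{-\infty}).
\]
The Fourier transform of $\la\Phi(\cdot)A_i\ra$ is proportional to $\hat\chi\,\omega^{-1/2}e^{-i\omega\tau}f_i$. This proves the claim, with $\zeta$ proportional to $\prod_i\hat\chi(p_i)\omega(p_i)^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
\textit{Distorted waves.} Let $0<q^2<\xi_P$ and write $\kappa=\kappa_P(q^2)$. Consider the even distribution
\[
\psi=\mathrm{p.v.}\,\frac{\vp_\xi}d+\pi(\delta_q+\delta_{-q}).
\]
Its pairing with $f\in\mathcal B$, with respect to $\dd k/2\pi$, is $\int_{\R+i\sigma}(f\vp_\xi/d)\frac{\dd k}{2\pi}+f(q)$. This is a bounded functional on $\mathcal B$, because $\vp_\xi=O(\la k\ra^{-2})$. We have $d\psi=\vp_\xi$ and $w\psi=\K\vp_\xi+w(\cdot,q)=\vp_\xi$. Thus $M(z)\psi=\psi$.

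A shift of the contour shows that the inverse Fourier transform of $\psi$ is
\begin{equation}\label{psi}
\check\psi(x)=\cos(qx)+\frac\kappa q\sin(q|x|)+O(e^{-\sigma|x|}).
\end{equation}
Define $\W$ like $\W_0$, with $\check\psi(x-y)$ in place of the cosine. Let $F$ be supported in a fixed compact subset of $\{q>0,\ E<E_*\}$. On such functions $\W$ is bounded in $L^2$, by \eqref{psi}. If $F$ is smooth, then
\begin{equation}\label{asympt}
\lim_{\tau\to\pm\infty}\big\|\W(e^{-iE\tau}F)-\W_0\big(e^{-iE\tau}(1\mp i\kappa/q)F\big)\big\|=0 .
\end{equation}
Indeed, the contribution of the remainder in \eqref{psi} tends to zero by the Riemann--Lebesgue lemma and dominated convergence. The rest of the difference is a superposition of the waves $e^{\mp iq|x-y|-iE\tau}$. Their phase is non-stationary, since $\partial_qE>0$.

\textit{States of the field theory.} Define
\[
\Psi_F=\sum_{n\ge0}(T-JJ^*+b)^nJ\,\W\big((z+b)^{-n-1}F\big).
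\]
By \eqref{comp} the series converges, and $F\mapsto\Psi_F$ is bounded. Pairing with test functions, and using \eqref{vw} and $M(z)\psi=\psi$, we find $J^*\Psi_F=\W F$. Shifting the summation index then gives
\[
\Psi_{zF}=(T-JJ^*)\Psi_F+J\W F=T\Psi_F .
\]
By polynomial approximation, $\Psi_F$ has energy at most $E_*$, and $e^{-iH\tau}\Psi_F=\Psi_{e^{-iE\tau}F}$.

\textit{Comparison.} Let $\Delta_\pm=\Psi_F-\Omega^\pm\big((1\mp i\kappa/q)F/\zeta\big)$. These vectors lie in $\HH^+$ and have energy at most $E_*$. Hence \eqref{comp} gives
\[
(z_*-\theta)\|\Delta_\pm\|^2\le\|J^*e^{-iH\tau}\Delta_\pm\|^2\qquad\text{for all }\tau .
\]
By Lemma \ref{l:LSZ} and \eqref{asympt}, the right side tends to zero as $\tau\to\pm\infty$. Thus
\[
\Omega^-\big((1+i\kappa/q)F/\zeta\big)=\Psi_F=\Omega^+\big((1-i\kappa/q)F/\zeta\big),
\]
and \eqref{S} follows by density.
\end{proof}

\section{Energy levels on the circle}\label{s:circle}

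We now prove Theorem \ref{thm2}. We first solve the eigenvalue problem for $[d-w]_L$ exactly, and then restore the error in \eqref{ML}.

Let $f(\xi)$ denote the left side of \eqref{QC}. It equals $q\tan(qL/2)$ if $PL/2\pi$ is even, and $-q\cot(qL/2)$ otherwise. Its poles $q_j^2$ satisfy $q_1\in\{\pi/L,2\pi/L\}$ and $q_{j+1}=q_j+2\pi/L$. The partial fraction expansion gives, for large $L$,
\begin{equation}\label{f'}
f'(\xi)=\frac4L\sum_{j\ge1}\frac{q_j^2}{(q_j^2-\xi)^2}\ge c\qquad(|\xi|\le4).
\end{equation}
For the lower bound it suffices to keep the terms with $3\le q_j\le4$. We also note that $f(-\eta)\le-\sqrt\eta/2$, and that $|f|>1$ within distance $L^{-3}$ of a pole.

\begin{lemma}\label{l:model}
Let $P$ be admissible and $L$ large. There is a real analytic function $\kappa_{P,L}$ on $I_P$ with
\[
|\kappa_{P,L}-\kappa_P|\le Ce^{-\sigma L},\qquad|\kappa_{P,L}|+|\kappa_{P,L}'|\le C\lambda^\gamma,
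\]
such that the kernel of $[d-w]_L$ has dimension one if $f(\xi)=\kappa_{P,L}(\xi)$, and is trivial otherwise.
\end{lemma}

\begin{proof}
Let $c_L(k)=i\cot(kL/2+PL/4)$. This function is odd, has poles with residue $2i/L$ on $\Gamma$, and equals $1+O(e^{-\sigma L})$ on $\R+i\sigma$.

Let $\vp\in\mathcal B$, and let $\psi$ be an even solution of $d\psi=\vp$ on $\Gamma$. We claim that there is a number $s$ such that, for all $u\in\mathcal B$ with $u=O(\la k\ra^{-2})$,
\begin{equation}\label{sum}
\frac1L\sum_{k\in\Gamma}u(k)\psi(k)=\int_{\R+i\sigma}\frac{u\vp}d\,c_L\frac{\dd k}{2\pi}+s\,u(q),\qquad 2f(\xi)s=-r(q)\vp(q).
\end{equation}
At a pole of $f$ the second equation means $s=0$. We claim further that, for given $\vp$, the map $\psi\mapsto s$ is a bijection onto the solutions of the second equation.

If $q\notin\Gamma$, then $f(\xi)\ne0$ and $\psi=\vp/d$. In this case \eqref{sum} is the residue theorem on the strip, and the last term comes from the poles at $\pm q$. If $q\in\Gamma$, then $f(\xi)=0$, and $\psi$ exists precisely when $\vp(q)=0$. The function $\vp/d$ is then analytic, and $\psi-\vp/d$ is an arbitrary even function supported at $\pm q$. This gives \eqref{sum} with arbitrary $s$, and the claims follow.

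Define $\K_L$ by inserting $c_L(k')$ in \eqref{K}. If $\psi$ lies in the kernel of $[d-w]_L$, then $\vp=L^{-1}\sum_{k'}w(\cdot,k')\psi(k')$ belongs to $\mathcal B$ and $d\psi=\vp$ on $\Gamma$. By \eqref{sum}, the kernel is thus isomorphic to the space of pairs $(\vp,s)$ with
\[
\vp=\K_L\vp+s\,w(\cdot,q),\qquad2f(\xi)s=-r(q)\vp(q).
\]
The first equation determines $\vp$ from $s$. The lemma follows with
\[
\kappa_{P,L}(\xi)=-\tfrac12r(q)\big((1-\K_L)^{-1}w(\cdot,q)\big)(q).
\]
Indeed, $\|\K_L-\K\|\le Ce^{-\sigma L}$, and the remarks after Definition \ref{d:kappa} apply to $\kappa_{P,L}$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that $P$ is not admissible, and let $z=e^{-t(4-3\ve/4)}$. Lemma \ref{l:d}(i) gives $d_z\ge c$ on $\R$. By \eqref{vw} and \eqref{ML}, $M_L(z)<1$ for small $\lambda$ and large $L$. Proposition \ref{p:BS} then yields $E_1>4-3\ve/4\ge(4-\ve)m$.

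Now let $P$ be admissible. Call $z\in[z_*,1]$ a \emph{model level} if $[d_z-w_z]_L$ has a nontrivial kernel. For energies below the one corresponding to $\xi=-\eta$, we again have $d_z\ge c$, so there are no model levels. By Lemma \ref{l:model}, the model levels are given by the solutions of $f=\kappa_{P,L}$ in $I_P$, and each has multiplicity one.

By \eqref{f'}, both $f-\kappa_{P,L}$ and $f-\kappa_P$ have slope at least $c$ on each interval of $I_P$ without poles, and both are negative at $-\eta$. Each of them therefore has exactly one zero in each such interval, except possibly in the last one, which is cut off at $\xi_P$. Corresponding zeros differ by $O(e^{-\sigma L})$. If only one of the two functions has a zero in the last interval, this zero is within $O(e^{-\sigma L})$ of $\xi_P$. Distinct zeros of the same function are separated by a pole, so their distance is at least $L^{-3}$.

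It remains to compare the model levels with the numbers $z_n=e^{-tE_n}$. We do so for energies up to $4-2\ve/3$. Let $\tilde e_n(z)$ be the eigenvalues of $1-[d_z-w_z]_L$ given by the max-min principle. They are continuous in $z$, and $|\tilde e_n-e_n|\le Ce^{-cL}$ by \eqref{ML}. The monotonicity in Proposition \ref{p:BS} has two consequences:
\begin{itemize}[leftmargin=*]
\item If $\tilde e_n(z)=1$, then $|z-z_n|\le Ce^{-cL}$.
\item The function $\tilde e_n-1$ changes sign within distance $Ce^{-cL}$ of $z_n$.
\end{itemize}
A model level satisfies $\tilde e_n(z)=1$ for exactly one $n$, because it has multiplicity one. Different model levels give different $n$, because their distance is at least $cL^{-3}$. By the second consequence every $n$ in the range considered occurs, and by the first the order is preserved. Hence the $n$-th largest model level is within $Ce^{-cL}$ of $z_n$. This proves the estimate, and the separation of the levels shows that the eigenvalues are simple.
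\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $n\ge2$ the solution $\xi_n$ lies beyond the first pole of $f$, so $\xi_n>(\pi/L)^2$. By Theorem \ref{thm2}, $E_n=E_P(q)$ with $|q^2-\xi_n|\le Ce^{-cL}$. The function $e^{ip_1L}S$ equals $1$ at $\xi_n$, and by \eqref{S} its derivative in $\xi$ is $O(L^2)$ between $q^2$ and $\xi_n$.
\end{proof}

\section{Covariance estimates}\label{s:cov}

This section contains the proofs of Propositions \ref{p:comp} and \ref{p:vol}. We work on a lattice, with bounds that are uniform in the spacing and in the volume.

\subsection{The Helffer--Sj\"ostrand representation}
Given $L\ge2$, choose $l\in[1,2)$ with $L\in2l\mathbb N$. Let $\beta\in2l\mathbb N$, and let $\Lambda$ be the lattice torus with periods $\beta,L$ and small spacing $a=2^{-j}l$. Points are written $x=(x^0,x^1)$, and sums over $\Lambda$ carry the weight $a^2$. Let $h=1-\Delta_a$, and let $\E_0$ be the Gaussian expectation with covariance $h^{-1}$. We put
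\[
V=\tfrac\lambda4\la\wick{\phi^4},1\ra,\qquad\E F=\E_0[Fe^{-V}]\big/\E_0e^{-V}.
\]
Wick ordering uses the variance $c_a$ of the free field on the infinite lattice. Unmarked norms and inner products of random objects are those of $L^2$, in the field and in all lattice variables.

Let $D_x=a^{-2}\partial/\partial\phi(x)$, $\LL=D^*D$ and $Q_s=e^{-s\LL}$. On functions $u(x,\phi)$ define
\[
A_0=\LL+h,\qquad A=A_0+3\lambda\wick{\phi^2}(x).
\]
The Helffer--Sj\"ostrand identities \cite{HS} are
\begin{equation}\label{HS}
DQ_s=e^{-sA}D,\qquad\Cov(F,F')=\la DF,A^{-1}DF'\ra .
\end{equation}
Thus $A$ describes a particle at $x$ that is coupled to a field with generator $\LL$. The following proposition, proved in Section \ref{s:form}, says that this coupling is weak.

\begin{proposition}\label{p:form}
For small $\lambda$ the following holds, uniformly in $\Lambda$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
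\item $\pm(A-A_0)\le\nu A_0$, where $\nu=C\lambda^{1/2}\le\frac12$.
\item $|\log\E_0e^{-V}|\le C\lambda\beta L$.
\item The two-point functions $G$ and $G^0$ of $\E$ and $\E_0$ satisfy $\|G-G^0\|_1+\|G-G^0\|_\infty\le1$.
\end{enumerate}
\end{proposition}

Part (i) and \eqref{HS} give
\begin{equation}\label{var}
\tfrac23\|A_0^{-1/2}DF\|^2\le\Var F\le2\|A_0^{-1/2}DF\|^2\le2\|h^{-1/2}DF\|^2 .
\end{equation}
By the resolvent identity, $A_0^{1/2}\big((A-z)^{-1}-(A_0-z)^{-1}\big)A_0^{1/2}$ has norm $O(\nu)$ at $z=0$ and on the rays $\frac14+e^{\pm i\pi/4}\R_+$. Integrating along these rays, we obtain
\begin{equation}\label{semi}
\big\|A_0^{1/2}(e^{-sA}-e^{-sA_0})A_0^{1/2}\big\|\le C\nu e^{-s/4}\qquad(s\ge1).
\end{equation}

We introduce the regularized derivatives
\[
B=e^{-h}Q_1D,\qquad\partial=e^{-h}B ,
\]
which are bounded by \eqref{var}. Each application creates a new lattice variable, and a subscript indicates the variable concerned. By \eqref{HS} and \eqref{semi}, in operator norm,
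\begin{equation}\label{inter}
B=DQ_1+O(\nu),\qquad DQ_s=e^{-(s-2)h}Q_{s-1}\partial+O(\nu e^{-s/4})\quad(s\ge2).
\end{equation}
In particular $B_2\partial_1=e^{-h_1-h_2}Q_1D_2D_1Q_1+O(\nu)$, and the main term is symmetric in the two variables. Hence $\partial_2\partial_1=e^{-h_2}B_1\partial_2+O(\nu)$. Repeating this exchange gives, for $i\le4$,
\begin{equation}\label{swap}
\partial_i\cdots\partial_1=B_{i-1}\cdots B_1\,e^{-(i-1)h_i}\partial_i+O(\nu).
\end{equation}

\subsection{Expansion of the covariance}
Put $\alpha=1-\ve/32$. The next lemma shows that each integration by parts improves the decay in time by one unit of mass, at the cost of a boundary term.

\begin{lemma}\label{l:exp}
Let $F$ be a real function of the field at time $0$, with $\E F=0$ and $\|F\|=1$. Let $F'$ be its translate by a time $t\in a\mathbb N$, $t\le\beta/2$. For $1\le n\le4$,
\[
|\Cov(F,F')|\le C\big(e^{-n\alpha t}+e^{8t}\nu\big)+C\sum_{1\le j<n}\|\E\partial^jF\|^2 ,
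\]
with $C$ independent of $t$.
\end{lemma}

\begin{proof}
By density we may assume that $F$ is smooth with bounded derivatives. Let $p_s$ be the heat kernel on the discrete time circle, and let $|\cdot|$ denote the distance to $0$ on this circle. Shifting the contour in the Fourier integral on $a\Z$ and summing over periods gives
\begin{equation}\label{heat}
p_s(\tau)\le Cp_s(0)e^{-5|\tau|}\qquad(0<s\le10).
\end{equation}
Since $DF$ is supported at $x^0=0$, the function $e^{-sh}DF$ is the product of $p_s(x^0)$ and a function of $(x^1,\phi)$.

\textit{Short times.} By \eqref{HS}, \eqref{var}, \eqref{semi} and the resolvent bound at $z=0$,
\[
\Cov(F,F')-\Cov(Q_5F,Q_5F')=\int_0^{10}\la DF,e^{-sA_0}DF'\ra\dd s+O(\nu).
\]
By the product structure and the Schwarz inequality, the integrand is bounded in modulus by
\[
\frac{p_s(t)}{p_s(0)}\la DF,e^{-sA_0}DF\ra^{1/2}\la DF',e^{-sA_0}DF'\ra^{1/2}.
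\]
Thus the integral is $O(e^{-5t})$, by \eqref{heat} and \eqref{var}.

\textit{Long times.} Let $f,f'$ be Hilbert space valued functions of the field, and let $s_0\ge2$. We have $\Cov(Q_{s_0}f,Q_{s_0}f')=2\int_{s_0}^\infty\la DQ_sf,DQ_sf'\ra\dd s$. By \eqref{inter}, this equals
\[
2\int_{s_0}^\infty\Big(\la\E\partial f,e^{-2(s-2)h}\E\partial f'\ra+\Cov\big(Q_{s-1}\partial f,Q_{s-1}e^{-2(s-2)h}\partial f'\big)\Big)\dd s+O(\nu\|f\|\|f'\|).
\]
We start from $s_0=5$ and apply this identity $n$ times, each time to the last covariance. The lower limits remain at least $2$, and $h\ge1$ makes all integrals converge. We obtain
\begin{equation}\label{iter}
|\Cov(Q_5F,Q_5F')|\le C\nu+C\sum_{j<n}\|\E\partial^jF\|^2+C\int_{[2,\infty)^n}|X(s)|\dd s_1\cdots\dd s_n ,
\end{equation}
where
\[
X(s)=\Big\la Q_{s_n-1}\partial^nF,\prod_{i=1}^ne^{-2(s_i-2)h_i}\,Q_{s_n-1}\partial^nF'\Big\ra .
\]

Introduce the weights $\rho(x)=e^{\alpha\min\{|x^0|,t\}}$ and $\rho'(x)=e^{\alpha\min\{|x^0-t|,t\}}$. Then $\rho\rho'\ge e^{\alpha t}$. Since $\log\rho$ is $\alpha$-Lipschitz,
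\[
\operatorname{Re}\,\rho^{-1}h\rho\ge1-2a^{-2}(\cosh(\alpha a)-1)\ge c
\]
for small $a$. Hence $\|\rho^{-1}e^{-sh}\rho'^{-1}\|\le e^{-cs-\alpha t}$. The last term in \eqref{iter} is therefore at most
\[
Ce^{-n\alpha t}\,\|\rho^{\otimes n}\partial^nF\|\,\|\rho'^{\otimes n}\partial^nF'\| .
\]
We use $\prod_i\rho(x_i)\le\sum_i\rho(x_i)^4$, the boundedness of $\partial$ and $B$, and \eqref{swap}. This gives
\[
\|\rho^{\otimes n}\partial^nF\|\le C\sum_{i=1}^n\|\rho^4e^{-(i-1)h}\partial F\|+Ce^{4t}\nu .
\]
The function $e^{-(i-1)h}\partial F$ depends on $x^0$ only through the factor $p_{i+1}(x^0)$. By \eqref{heat}, $\|\rho^4p_{i+1}\|_2\le C\|p_{i+1}\|_2$. Thus $\|\rho^{\otimes n}\partial^nF\|\le C(1+e^{4t}\nu)$. The same bound holds for $F'$ and $\rho'$, and the lemma follows.
\end{proof}

For even $F$ the terms with odd $j$ vanish. The term $j=2$ is controlled by the overlap of $F$ with two time-zero fields.

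\begin{lemma}\label{l:two}
For $F$ as in Lemma \ref{l:exp}, let $N(F)$ be the $L^2$ norm of $(x,y)\mapsto\E[F\Phi(x)\Phi(y)]$, where $x,y$ run over the spatial circle. Then $N(F)\le C$ and
\[
\|\E\partial^2F\|\le CN(F)+C\nu^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\Theta(x,y)=\E[F\phi(x)\phi(y)]$ for $x,y\in\Lambda$. For a kernel $k$ on $\Lambda^2$ put $u_k(x)=\phi(k(x,\cdot))$. Two applications of \eqref{var} give $\Var\la\phi\otimes\phi,k\ra\le16\|h_1^{-1/2}h_2^{-1/2}k\|^2$. Therefore
\begin{equation}\label{Th1}
\|h_1^{1/2}h_2^{1/2}\Theta\|\le4 .
\end{equation}
The trace inequality $\|v|_{x^0=0}\|^2\le C\|v\|\|h^{1/2}v\|$ now gives $N(F)\le C$.

\textit{Step 1: integration by parts.} For deterministic $f$ we have $D(\lambda\wick{\phi^3}(f))=(A-A_0)f$. Hence \eqref{var} gives $\|\lambda\wick{\phi^3}(f)\|\le C\nu\|h^{1/2}f\|$. Since $D^*f=\phi(hf)+\lambda\wick{\phi^3}(f)$, it follows that for every $F_1\in L^2$,
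\begin{equation}\label{ibp1}
\E\partial F_1=he^{-2h}\E[F_1\phi]+O(\nu\|F_1\|).
\end{equation}
Similarly, $D^*u_k=\la\phi\otimes\phi,h_1k\ra+R+\mathrm{const}$, where $R$ is the lattice sum of $\lambda\wick{\phi^3}(x)u_k(x)$. We have
\[
D_xR=((A-A_0)u_k)(x)+\lambda\wick{\phi^3}(k(\cdot,x)),\qquad\|A_0^{1/2}u_k\|^2\le3\|h_1^{1/2}k\|^2 .
\]
By \eqref{var}, $\Var R\le C\nu^2\|h_1^{1/2}k\|^2$. Thus
\begin{equation}\label{ibp2}
\la DF,u_k\ra=\la h_1\Theta,k\ra+O(\nu\|h_1^{1/2}k\|).
\end{equation}

\textit{Step 2: the second derivative.} By \eqref{ibp1}, $\E\partial^2F=h_2e^{-2h_2}\E[\partial F\otimes\phi]+O(\nu)$. The pairing of $\E[\partial F\otimes\phi]$ with $k$ is $\la DF,Q_1u_{k'}\ra$, where $k'=e^{-2h_1}k$.

Let $v=Q_1u_{k'}-u_{e^{-h_2}k'}$. Then $\E v=0$ and $D_2v=(e^{-A}-e^{-A_0})k'$, where the operators act on the second variable and on the field. By \eqref{var} and \eqref{semi},
\[
\|A_0^{1/2}v\|^2=\|D_2v\|^2+\|h_1^{1/2}v\|^2\le3\|h_1^{1/2}D_2v\|^2\le C\nu^2\|k\|^2 .
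\]
Hence $\la DF,v\ra=O(\nu\|k\|)$. Together with \eqref{ibp2}, this yields
\begin{equation}\label{E2}
\E\partial^2F=h_1h_2e^{-2h_1-3h_2}\Theta+O(\nu).
\end{equation}

\textit{Step 3: restriction to time zero.} Let $\Pi v$ be the function that equals $v$ at $x^0=0$ and is annihilated by $h$ elsewhere. The operator $\Pi$ is an orthogonal projection for the norm $\|h^{1/2}\cdot\|$. It commutes with spatial translations, and $\|\Pi v\|\le C\|v|_{x^0=0}\|$.

Take $k=(1-\Pi_1)\Theta$ in \eqref{ibp2}. The left side vanishes, since $DF$ is supported at $x^0=0$. Hence $\|h_1^{1/2}(1-\Pi_1)\Theta\|\le C\nu$. By symmetry, $v=(1-\Pi_2)\Theta$ satisfies $\|v\|\le C\nu$, while $\|h_1^{1/2}v\|\le4$ by \eqref{Th1}. The trace inequality gives $\|\Pi_1v\|\le C\nu^{1/2}$. Therefore
\[
\Theta=\Pi_1\Pi_2\Theta+O(\nu^{1/2}).
\]
At spatial momentum $p$ we have $h\ge4p^2/\pi^2$, so that $he^{-2h}\le Ce^{-p^2/2}\le C\hat\chi(p)$. The lattice Fourier transform of $\chi$ is at least $\hat\chi(p)$, by Poisson summation. The main term in \eqref{E2} is thus bounded by $CN(F)+C\nu^{1/2}$.
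\end{proof}

\subsection{Proofs of Propositions \ref{p:comp} and \ref{p:vol}}

\begin{proof}[Proof of Proposition \ref{p:comp}]
Apply the two lemmas to smooth bounded functions of finitely many smeared time-zero fields. Let $a\to0$ and then $\beta\to\infty$, using (F1). By density, the case $n=4$ gives
\[
\la\Psi,e^{-tH_L}\Psi\ra\le C\big(e^{-(4-\ve/8)t}+e^{8t}\nu\big)\|\Psi\|^2+Cg^{-2}\|J_L^*\Psi\|^2\qquad(\Psi\in\HH_L^+),
\]
and Lemma \ref{l:two} also gives $\|J_L\|\le Cg$. We choose $g^2\ge C$, then $t$ large, and finally $\lambda_0$ small. This proves \eqref{comp}.
\end{proof}

In the same way, the case $n=1$ of Lemma \ref{l:exp} shows that
\begin{equation}\label{gap}
H_L\ge\tfrac12\quad\text{on }\Omega_L^\perp .
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:vol}]
(i) Applying \eqref{var} to $\phi(f)^n$ shows inductively that $\E\phi(f)^{2n}\le C_n\|h^{-1/2}f\|^{2n}$. These bounds pass to all the limit measures. By the Schwarz inequality, it is then enough to prove that $\mu_{\infty,L}$ and $\mu$, restricted to the square, are at distance $O(e^{-cL})$ in total variation.

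Let $H_L^0$ be the free Hamiltonian. The Feynman--Kac formula and Proposition \ref{p:form}(ii) show that the constant in \eqref{H} differs from its free value by $O(\lambda L)$. They also give, for $\beta_1\in2l\mathbb N$,
\[
\log\Tr e^{-\beta_1H_L}\le\log\Tr e^{-\beta_1H_L^0}+C\lambda\beta_1L\le C(e^{-\beta_1/2}+\lambda\beta_1)L .
\]
For $\beta_1$ of large constant size and small $\lambda$, the right side is at most $L/40$. With \eqref{gap} we obtain, for large $L$,
\[
\Tr e^{-\beta H_L}-1\le e^{-(\beta-\beta_1)/2+L/40}\le Ce^{-L/40}\qquad(\beta\ge L/10).
\]

Let $F$ be a bounded function of the field in a time interval of length $s\le\beta-L/10$. By (F1) there is an operator $\hat F$ with $\|\hat F\|\le\|F\|_\infty$ such that
\[
\E_{\mu_{\beta,L}}F=\frac{\Tr\hat Fe^{-(\beta-s)H_L}}{\Tr e^{-\beta H_L}},\qquad\E_{\mu_{\infty,L}}F=\la\Omega_L,\hat F\Omega_L\ra .
\]
These two numbers differ by at most $Ce^{-L/40}\|F\|_\infty$. The same holds with the axes exchanged. Consequently, on the square, consecutive measures in the list
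\[
\mu_{\infty,L},\quad\mu_{L,L},\quad\mu_{L,\infty},\quad\mu_{L,2L},\quad\mu_{\infty,2L}
\]
are at distance $O(e^{-L/40})$. We repeat this with $2L,4L,\dots$ and sum the errors. By (F2) the limit is $\mu$.

(ii) The Lebowitz and first skeleton inequalities \cite{BFS1} state that the truncated four-point function $U$ on the lattice satisfies
\begin{equation}\label{skel}
0\le-U(x_1,\dots,x_4)\le6\lambda\,a^2\sum_{y\in\Lambda}\prod_{i=1}^4G(x_i-y).
\end{equation}
After smearing with $f_1,\dots,f_4$, this is at most $6\lambda\|G*|f_1|\|_1\prod_{i\ge2}\|G*|f_i|\|_\infty$. For the test functions in question these norms are bounded, by Proposition \ref{p:form}(iii). The bound passes to the limit.
\end{proof}

\section{Form estimates}\label{s:form}

It remains to prove Proposition \ref{p:form}. We combine a log-Sobolev inequality with an exponential moment bound for the local size of $\wick{\phi^2}$.

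\subsection{The log-Sobolev inequality}
The following lemma is proved in \cite{BD} for square tori. We need rectangular ones, so we include the short argument, which follows \cite{BD,BFS2}.

\begin{lemma}\label{l:LSI}
For small $\lambda$, Proposition \ref{p:form}(iii) holds, and $\operatorname{Ent}(f^2)\le2e^4\|Df\|^2$ for all $f$.
\end{lemma}

\begin{proof}
Add a mass term $\frac1{2s}\|\phi\|_2^2$ to the action, where $0<s\le\infty$, and put $M^2=1+1/s$. In this proof $G$ and $G^0$ denote the resulting interacting and free two-point functions, and $\chi_s=\|G\|_1$. The criterion of \cite[Section 2]{BD} holds on any finite graph. It states that $\operatorname{Ent}(f^2)\le2C_{\rm LS}\|Df\|^2$ with
\begin{equation}\label{crit}
C_{\rm LS}=\int_0^\infty\exp\Big(-2\int_0^\tau\Big(\frac1s-\frac{\chi_s}{s^2}\Big)\dd s\Big)\dd\tau .
\end{equation}

Integration by parts and \eqref{skel} give
\[
G-G^0=-3\lambda(G(0)-c_a)\,G^0*G+G^0*R,\qquad0\le R\le6\lambda^2G^3*G .
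\]
By Fourier transformation, $\|G^0\|_p^p\le CM^{-2}$ for $p=1,2,3$, and $|G^0(0)-c_a|\le C(1+\log M)$. Let $y=M^2\|G-G^0\|_1+\|G-G^0\|_\infty$. If $y\le1$, then $\|G\|_p^p\le CM^{-2}$ for $p=1,2,3$. Young's inequality then gives
\[
y\le C\lambda(1+\log M)M^{-2}\le(2M)^{-1}
\]
for small $\lambda$. Since $y$ is continuous in $\lambda$ and vanishes at $\lambda=0$, this bound holds without the assumption $y\le1$.

The case $s=\infty$ is Proposition \ref{p:form}(iii). In general $\chi_s\le M^{-2}+M^{-3}$, and hence
\[
\frac1s-\frac{\chi_s}{s^2}\ge\frac1{1+s}-\frac1{s^{1/2}(1+s)^{3/2}} .
\]
The last term has integral $2$ over $(0,\infty)$. Thus \eqref{crit} gives $C_{\rm LS}\le e^4$.
\end{proof}

\subsection{Exponential moments}
Divide $\Lambda$ into squares $B$ of side $l$. There is an even number of them in each direction. Sobolev norms on $B$ involve only the bonds inside $B$. Define
\[
Y_B(\phi)=\sup\Big\{|\la\wick{\phi^2},u^2\ra_B|-\lambda^{-1/2}\|u\|_{H^1(B)}^2\ :\ u\text{ real},\ \|u\|_{L^2(B)}=1\Big\}.
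\]

\begin{lemma}\label{l:Y}
Proposition \ref{p:form}(ii) holds, and there is a constant $c_1$ with $\E\exp(c_1\lambda^{1/2}Y_B)\le C$.
\end{lemma}

\begin{proof}
\textit{Gaussian bounds.} Norms in this proof are taken on $B$. Let $Z_B\ge1$ be the smallest number such that
\[
|\la\wick{\phi^n},f\ra_B|\le Z_B\|f\|_1^{4/5}\|f\|_{W^{1,1}}^{1/5}\qquad\text{for all }f\text{ and }1\le n\le4 .
\]
Let $\mathcal A_j$ denote averaging over the dyadic squares of side $2^{-j}l$. Then
\[
\|(\mathcal A_{j+1}-\mathcal A_j)f\|_1\le C\min\{\|f\|_1,2^{-j}\|f\|_{W^{1,1}}\},
\]
and hence $Z_B\le1+C\sum_{j,n}2^{-j/5}\|\mathcal A_j\wick{\phi^n}\|_\infty$. The covariance has a logarithmic singularity. By hypercontractivity, each of the $4^j$ values of $\mathcal A_j\wick{\phi^n}$ therefore has $L^p(\E_0)$ norm at most $C_p(1+j)^2$. Taking $p>10$, we conclude that $\E_0Z_B^p\le C_p$.

\textit{Deterministic bounds.} Let $v$ be any function on $B$, and write $Z=Z_B(\phi)$. For $1\le j\le3$,
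\[
|\la\wick{\phi^{4-j}},v^j\ra_B|\le CZ\|v\|_4^{j-1/5}\|v\|_{H^1}^{1/5}.
\]
Let $V_B$ be the part of $V$ that belongs to $B$. Young's inequality gives, with a numerical exponent $p$,
\begin{equation}\label{VB}
V_B(\phi+v)\ge\lambda\big(\tfrac18\|v\|_4^4-\tfrac14\|v\|_{H^1}^2-CZ^p\big).
\end{equation}

Next let $\|u\|_2=1$ and $y=\|u\|_{H^1}\ge1$. The Gagliardo--Nirenberg inequality reads $\|u\|_r\le C_ry^{1-2/r}$ for $2\le r<\infty$. It gives
\[
\|vu^2\|_1\le\|v\|_8\|u\|_{16/7}^2\le C\|v\|_{H^1}y^{1/4},\qquad\|vu^2\|_{W^{1,1}}\le C\|v\|_{H^1}y^{3/2}.
\]
Expanding $\wick{(\phi+v)^2}=\wick{\phi^2}+2\phi v+v^2$, we find
\[
|\la\wick{(\phi+v)^2},u^2\ra_B|\le C\big(Zy^{1/5}+Z\|v\|_{H^1}y^{1/2}+\|v\|_4^2\,y\big).
\]
Another application of Young's inequality yields
\begin{equation}\label{YB}
Y_B(\phi+v)\le C_1\lambda^{1/2}\|v\|_4^4+\|v\|_{H^1}^2+CZ^p .
\end{equation}

\textit{Conclusion.} Talagrand's transport inequality \cite{Tal} and the variational formula for the entropy imply
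\[
\log\E_0e^W\le\E_0\sup_v\big(W(\phi+v)-\tfrac12\la v,hv\ra\big).
\]
For $W=-V$, inequality \eqref{VB} gives $\log\E_0e^{-V}\le C\lambda\beta L$. The opposite bound follows from Jensen's inequality, since $\E_0V\le C\lambda\beta L$. This proves Proposition \ref{p:form}(ii).

Now let $c_1=\min\{\frac14,\frac1{8C_1}\}$ and $W=c_1\lambda^{1/2}\sum_BY_B-V$. By \eqref{VB} and \eqref{YB}, $\log\E_0e^W\le C\beta L$. Thus
\[
\E\prod_B\exp(c_1\lambda^{1/2}Y_B)\le e^{C\beta L}.
\]
The measure is reflection positive in the lines between the squares. The chessboard estimate \cite{FILS} therefore bounds $\E\exp(c_1\lambda^{1/2}Y_B)$ by the power $l^2/(\beta L)$ of the left side.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:form}]
Only part (i) remains. Let $u(x,\phi)$ be real, and put $f_B(\phi)=\|u(\cdot,\phi)\|_{L^2(B)}$. By the definition of $Y_B$,
\[
|\la u,\wick{\phi^2}u\ra|\le\lambda^{-1/2}\la u,hu\ra+\sum_B\E[Y_Bf_B^2].
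\]
The entropy inequality and Lemmas \ref{l:LSI} and \ref{l:Y} give
\[
c_1\lambda^{1/2}\,\E[Y_Bf_B^2]\le\operatorname{Ent}(f_B^2)+\|f_B\|^2\log\E e^{c_1\lambda^{1/2}Y_B}\le C\big(\|Df_B\|^2+\|f_B\|^2\big).
\]
By the Schwarz inequality $\sum_B\|Df_B\|^2\le\la u,\LL u\ra$, and clearly $\sum_B\|f_B\|^2=\|u\|^2$. Hence
\[
3\lambda|\la u,\wick{\phi^2}u\ra|\le C\lambda^{1/2}\la u,A_0u\ra ,
\]
which is the claim.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AHZ} S. Albeverio, R. H\o egh-Krohn, B. Zegarli\'nski, \emph{Uniqueness of Gibbs states for general $P(\phi)_2$-weak coupling models by cluster expansion}, Commun. Math. Phys. 121 (1989).
\bibitem{Araki} H. Araki, \emph{Mathematical Theory of Quantum Fields}, Oxford University Press, 1999.
\bibitem{BM} V. Bach, J. S. M\o ller, \emph{Correlation at low temperature. I. Exponential decay}, J. Funct. Anal. 203 (2003).
\bibitem{BL} Z. Bajnok, M. L\'ajer, \emph{Truncated Hilbert space approach to the 2d $\phi^4$ theory}, JHEP 10 (2016); arXiv:1512.06901.
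\bibitem{BG} N. Barashkov, M. Gubinelli, \emph{A variational method for $\Phi^4_3$}, Duke Math. J. 169 (2020).
\bibitem{BD} R. Bauerschmidt, B. Dagallier, \emph{Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures}, Comm. Pure Appl. Math. 77 (2024); arXiv:2202.02295.
\bibitem{BDW} R. Bauerschmidt, B. Dagallier, H. Weber, \emph{Holley--Stroock uniqueness method for the $\varphi^4_2$ dynamics}, arXiv:2504.08606.
\bibitem{BDY} R. A. Brice\~no, J. J. Dudek, R. D. Young, \emph{Scattering processes and resonances from lattice QCD}, Rev. Mod. Phys. 90 (2018).
\bibitem{BFS1} D. Brydges, J. Fr\"ohlich, A. Sokal, \emph{The random-walk representation of classical spin systems and correlation inequalities. II. The skeleton inequalities}, Commun. Math. Phys. 91 (1983).
\bibitem{BFS2} D. Brydges, J. Fr\"ohlich, A. Sokal, \emph{A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories}, Commun. Math. Phys. 91 (1983).
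\bibitem{DE} J. Dimock, J.-P. Eckmann, \emph{Spectral properties and bound-state scattering for weakly coupled $\lambda P(\phi)_2$ models}, Ann. Phys. 103 (1977).
\bibitem{DG} P. Duch, M. Gubinelli, \emph{Mass gap for the fractional $\Phi^4_2$ model}, arXiv:2611.17119.
\bibitem{Fr} K. Fredenhagen, \emph{A remark on the cluster theorem}, Commun. Math. Phys. 97 (1985).
\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb, B. Simon, \emph{Phase transitions and reflection positivity. I}, Commun. Math. Phys. 62 (1978).
\bibitem{GJ} J. Glimm, A. Jaffe, \emph{Quantum Physics. A Functional Integral Point of View}, 2nd ed., Springer, 1987.
\bibitem{GJS} J. Glimm, A. Jaffe, T. Spencer, \emph{The Wightman axioms and particle structure in the $P(\phi)_2$ quantum field model}, Ann. of Math. 100 (1974).
\bibitem{GRS1} F. Guerra, L. Rosen, B. Simon, \emph{The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics}, Ann. of Math. 101 (1975).
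\bibitem{GRS2} F. Guerra, L. Rosen, B. Simon, \emph{Boundary conditions for the $P(\phi)_2$ Euclidean field theory}, Ann. Inst. H. Poincar\'e A 25 (1976).
\bibitem{HS} B. Helffer, J. Sj\"ostrand, \emph{On the correlation for Kac-like models in the convex case}, J. Stat. Phys. 74 (1994).
\bibitem{HK} R. H\o egh-Krohn, \emph{Relativistic quantum statistical mechanics in two-dimensional space-time}, Commun. Math. Phys. 38 (1974).
\bibitem{HY} K. Huang, C. N. Yang, \emph{Quantum-mechanical many-body problem with hard-sphere interaction}, Phys. Rev. 105 (1957).
\bibitem{KSS} C. H. Kim, C. T. Sachrajda, S. R. Sharpe, \emph{Finite-volume effects for two-hadron states in moving frames}, Nucl. Phys. B 727 (2005).
\bibitem{Led} M. Ledoux, \emph{L'alg\`ebre de Lie des gradients it\'er\'es d'un g\'en\'erateur markovien}, Ann. Sci. \'Ecole Norm. Sup. 28 (1995).
\bibitem{L1} M. L\"uscher, \emph{Volume dependence of the energy spectrum in massive quantum field theories. I. Stable particle states}, Commun. Math. Phys. 104 (1986).
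\bibitem{L2} M. L\"uscher, \emph{Volume dependence of the energy spectrum in massive quantum field theories. II. Scattering states}, Commun. Math. Phys. 105 (1986).
\bibitem{L3} M. L\"uscher, \emph{Two-particle states on a torus and their relation to the scattering matrix}, Nucl. Phys. B 354 (1991).
\bibitem{LW} M. L\"uscher, U. Wolff, \emph{How to calculate the elastic scattering matrix in two-dimensional quantum field theories by numerical simulation}, Nucl. Phys. B 339 (1990).
\bibitem{RZZ} M. R\"ockner, R. Zhu, X. Zhu, \emph{Restricted Markov uniqueness for the stochastic quantization of $P(\Phi)_2$ and its applications}, J. Funct. Anal. 272 (2017).
\bibitem{RG} K. Rummukainen, S. Gottlieb, \emph{Resonance scattering phase shifts on a non-rest-frame lattice}, Nucl. Phys. B 450 (1995).
\bibitem{Sp} T. Spencer, \emph{The decay of the Bethe--Salpeter kernel in $P(\varphi)_2$ quantum field models}, Commun. Math. Phys. 44 (1975).
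\bibitem{SZ} T. Spencer, F. Zirilli, \emph{Scattering states and bound states in $\lambda P(\phi)_2$}, Commun. Math. Phys. 49 (1976).
\bibitem{Tal} M. Talagrand, \emph{Transportation cost for Gaussian and other product measures}, Geom. Funct. Anal. 6 (1996).
\end{thebibliography}

\end{document}
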